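\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\allowdisplaybreaks[3]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\px}{\partial_x}
\newcommand{\wt}[1]{\widetilde{#1}}
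\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eee}{\mathrm e}
\newcommand{\ud}{\mathrm{\,d}}

\title[Classification of pure multi-solitons]{Classification of pure multi-solitons \\ with arbitrary non-critical speeds for \\ generalized Korteweg-de Vries equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the solutions of $\partial_t u = -\px(\px^2 u + f(u))$ which converge in $H^1$, as $t\to\infty$, to a sum of $K$ solitons whose mutual distances tend to infinity. The number $K$ is arbitrary, the limit speeds may coincide in any pattern, and each soliton may be stable or unstable. Only $L^2$-critical speeds are excluded, and no rate of convergence is assumed.

Such solutions exist if and only if consecutive solitons of equal speed have opposite signs when they are stable and equal signs when they are unstable. In a group of $n$ solitons of speed $c$, the $j$-th distance is always $\frac{1}{\sqrt c}\log\frac{(\kappa t)^2}{j(n-j)}+o(1)$. The solutions with given speeds and signs form a topological manifold of dimension $K+K_u$, where $K_u$ is the number of unstable solitons. For $K=2$, this settles two questions of Jendrej: the stable two-soliton with equal speeds is unique up to the symmetries of the equation, and the unstable ones form a four-dimensional manifold.
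\end{abstract}

\maketitle

\section{Introduction}
\subsection{Setting of the problem}
This paper is about the equation
\begin{equation}
\label{eq:kdv}\tag{gKdV}
\partial_t u = -\px\big(\px^2 u + f(u)\big),\qquad u(t)\in H^1(\bR).
\end{equation}
Our hypotheses on the nonlinearity are those of \cite{J}: $f\in C^3(\bR)$ is odd, not identically zero, convex on $[0,\infty)$, and $f'(0)=0$. The model case is $f(u)=|u|^{p-1}u$ with $p\geq 3$. The flow preserves the $L^2$ norm and the energy
\[
E(u):=\int_\bR\Big(\frac12(\px u)^2-F(u)\Big)\ud x,\qquad F(u):=\int_0^u f.
\]

For $0<v<v_*:=\lim_{u\to\infty}f(u)/u$, let $Q_v\in H^1$ be the positive even solution of $\px^2Q_v+f(Q_v)=vQ_v$. The functions $\pm Q_v(x-vt-x_0)$ are the \emph{solitons} of speed $v$. We put
\[
\wt Q_v:=\partial_vQ_v,\qquad d(v):=\int_\bR Q_v\wt Q_v\ud x,\qquad k_0(v):=\lim_{x\to\infty}\eee^{\sqrt vx}Q_v(x)>0.
\]
A soliton is stable when $d(v)>0$ and linearly unstable when $d(v)<0$. Speeds with $d(v)=0$ are called \emph{critical}. In the model case, these three situations correspond to $p<5$, $p>5$ and $p=5$.

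Throughout the paper we fix $K\geq1$, signs $\sigma_1,\dots,\sigma_K\in\{-1,1\}$ and speeds
\begin{equation}
\label{eq:speeds}
0<c_1\leq\dots\leq c_K<v_*,\qquad d_k:=d(c_k)\neq0 .
\end{equation}
A \emph{pure multi-soliton} is a solution $u$, defined for all large $t$, such that for some continuous functions $x_k(t)$
\begin{equation}
\label{eq:pure}
\lim_{t\to\infty}\Big\|u(t)-\sum_{k=1}^K\sigma_kQ_{c_k}(\cdot-x_k(t))\Big\|_{H^1}=0,\qquad \lim_{t\to\infty}\big(x_{k+1}(t)-x_k(t)\big)=\infty .
\end{equation}

For distinct speeds and power nonlinearities, these solutions are well understood. Martel \cite{Martel05} proved existence and uniqueness for $p\leq5$. For $p>5$, they were constructed by C\^ote, Martel and Merle \cite{CMM} and classified by Combet \cite{Combet}.

Much less is known when some speeds coincide, because the interactions then govern the motion. For the integrable case $f(u)=u^3$, explicit examples go back to Wadati and Ohkuma \cite{WO}. Nguyen \cite{Nguyen} constructed a two-soliton with equal speeds for integers $p\geq3$, $p\neq5$. The work closest to ours is that of Jendrej \cite{J}. He proved that if $K=2$, $c_1=c_2=c$ and $d(c)<0$, then \eqref{eq:pure} forces $\sigma_1=\sigma_2$ and $x_2(t)-x_1(t)=\frac2{\sqrt c}\log(\kappa t)+o(1)$. He left open the stable case and the case $K\geq3$, and conjectured that the unstable two-solitons form a four-dimensional manifold. We resolve these three problems, for all speeds satisfying \eqref{eq:speeds}.

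\subsection{Formal prediction of the dynamics}
A \emph{cluster} is a maximal set of indices sharing the same speed. We write
\[
\cG:=\{1\leq k<K: c_k=c_{k+1}\},\qquad \ell_k:=x_{k+1}-x_k,\qquad \kappa(c):=k_0(c)\sqrt{\frac{2c^{3/2}}{|d(c)|}} .
\]
For $k\in\cG$ we set
\[
\iota_k:=-\sigma_k\sigma_{k+1}\sgn d_k,\qquad G_k(\bs x):=\frac{\kappa(c_k)^2}{\sqrt{c_k}}\,\eee^{-\sqrt{c_k}\,\ell_k}.
\]
For the other indices $k\in\{0,\dots,K\}$, both quantities are zero. To leading order, the positions should obey the Toda-type system
\begin{equation}
\label{eq:toda}
x_k''=\cF_k(\bs x):=\iota_kG_k(\bs x)-\iota_{k-1}G_{k-1}(\bs x).
\end{equation}
We call the signs \emph{admissible} if all the forces are attractive, that is, if $\iota_k=1$ for all $k\in\cG$. In other words, the signs alternate in each stable cluster and are constant in each unstable cluster.

For admissible signs, \eqref{eq:toda} has an explicit solution $\bs x^*$. If $k$ is the $j$-th element of a cluster of size $n$ and speed $c$, then
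\begin{equation}
\label{eq:xstar}
x_k^*(t):=ct+\frac1{\sqrt c}\Big((2j-n-1)\log(\kappa(c)t)+\log\frac{(n-j)!}{(j-1)!}\Big),\qquad G_k(\bs x^*(t))=\frac{j(n-j)}{\sqrt c\,t^2}.
\end{equation}

\subsection{Statements of the results}
\label{ssec:results}
The first theorem says that \eqref{eq:xstar} is the only possible behavior.

\begin{theorem}
\label{thm:asym}
Assume \eqref{eq:speeds} and let $u$ be a solution satisfying \eqref{eq:pure}. Then the signs are admissible. Moreover, there exists $\bs x^\infty\in\bR^K$, constant on each cluster, such that $\bs x(t)-\bs x^*(t)\to\bs x^\infty$ and, for every $\beta<1$,
\[
\Big\|u(t)-\sum_{k=1}^K\sigma_kQ_{c_k}\big(\cdot-x_k^*(t)-x_k^\infty\big)\Big\|_{H^1}=O(t^{-\beta})\qquad\text{as }t\to\infty.
\]
\end{theorem}

To describe all these solutions, we need coordinates. For $\Gamma=(\bs x,\bs v)$, let
\[
R_k:=\sigma_kQ_{v_k}(\cdot-x_k),\qquad U=U(\Gamma):=\sum_{k=1}^KR_k .
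\]
Let $\cP_\delta$ be the convex set of pairs $(\Gamma,\eps)$ such that $|\bs v-\bs c|<\delta$, $\|\eps\|_{H^1}<\delta$ and $\ell_k>1/\delta$ for $1\leq k<K$. Let $\cU_\delta$ be the set of functions
\begin{equation}
\label{eq:decomp}
u=U(\Gamma)+\eps,\qquad(\Gamma,\eps)\in\cP_\delta,\qquad\la\eps,R_k\ra=\la\eps,\px R_k\ra=0\quad\text{for all }k.
\end{equation}
For small $\delta$, this is an open subset of $H^1$ and the decomposition is unique.

Let $K_u$ be the number of indices with $d_k<0$. For each of them, the linearized flow around the soliton has one exponentially decaying mode. Its amplitude is $a_k:=\la\eps,\alpha_{c_k}(\cdot-x_k)\ra$, where $\alpha_c$ is recalled in \eqref{eq:Yalpha}. Thus each $u\in\cU_\delta$ has coordinates $(\bs x,\bs a)\in\bR^K\times\bR^{K_u}$.

\begin{theorem}
\label{thm:classif}
Assume \eqref{eq:speeds} and let the signs be admissible. For every sufficiently small $\delta>0$ there exists $\eta>0$ such that the following holds, with
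\[
\cD:=\{(\bs x,\bs a)\in\bR^K\times\bR^{K_u}:|\bs a|<\eta\text{ and }\ell_k>1/\eta\text{ for }1\leq k<K\}.
\]
\begin{enumerate}[(i)]
\item For each $\xi\in\cD$ there is exactly one pure multi-soliton $u_\xi:[0,\infty)\to\cU_\delta$ such that $u_\xi(0)$ has coordinates $\xi$.
\item The map $\xi\mapsto u_\xi(0)$ is locally Lipschitz with values in $L^2$, and is a homeomorphism of $\cD$ onto a subset $\cW_\loc$ of $H^1$.
\item Every pure multi-soliton belongs to $\cW_\loc$ for all large times. The set $\cW$ of initial data of pure multi-solitons is a topological manifold of dimension $K+K_u$, whose inclusion in $H^1$ is continuous.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{cor:two}
Let $K=2$, $c_1=c_2=c$ and $d(c)\neq0$. Pure two-solitons exist if and only if $\sigma_1\sigma_2=-\sgn d(c)$, and all of them satisfy
\[
x_2(t)-x_1(t)=\frac2{\sqrt c}\log(\kappa(c)t)+o(1).
\]
If $d(c)>0$, there is only one, up to translations in space and time and the symmetry $u\mapsto-u$. If $d(c)<0$, those with given signs form a four-dimensional manifold.
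\end{corollary}

\begin{remark}
If $\cG\neq\emptyset$, the rate in Theorem~\ref{thm:asym} cannot be improved to $o(t^{-1})$ for all solutions, as one sees by translating in time. To our knowledge, even the existence statement in Theorem~\ref{thm:classif} is new for non-integrable equations when $K\geq3$ and $\cG\neq\emptyset$.
\end{remark}

\begin{remark}
We prove nothing about critical speeds, and the conclusions above do not extend to them. For $p=5$, Lan and Yuan \cite{LY} constructed a three-soliton with equal speeds, signs $(+,-,-)$ and distances $3\log t+O(1)$. We also do not address the differentiability of $\cW$.
\end{remark}

\begin{remark}
The form of our statements is modeled on the classification of kink clusters for scalar wave equations by Jendrej and Lawrie \cite{JL}, which followed \cite{JKL}. The solution \eqref{eq:xstar} of the attractive Toda system and the parametrization by initial positions both appear in \cite{JL}. Uniqueness is proved there for positions close to the explicit trajectory. Theorem~\ref{thm:classif} allows all widely separated positions.
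\end{remark}

\subsection{Main elements of the proof}
In \cite{J}, the error term is controlled by the coercivity of the conservation laws, and this is what restricts the result to unstable solitons. We use a local energy decay estimate instead. Roughly speaking, it reads
\[
\|\eps(t)\|_{L^2}^2+\int_t^\infty\|\eps\|_\loc^2\ud\tau\lesssim\int_t^\infty(\text{interaction})^2\ud\tau,
\]
whatever the signs of the $d_k$ are. The error enters the equations for the speeds only through terms comparable to these two integrands. Its total effect is therefore negligible with respect to that of the interaction, and we know this before having any decay rate.

For one soliton, the estimate comes from the exponentially weighted spaces of Pego and Weinstein \cite{PW94}. We check their spectral condition with the virial identity of Martel \cite{Martel06} and Martel and Merle \cite{MM08}. That such an identity excludes imaginary eigenvalues was noted by Koch and Marzuola \cite{KM}. To pass to $K$ solitons at uncontrolled distances, we combine this with the monotonicity of the localized $L^2$ norm \cite{Kato,MMT}. Backward in time, radiation travels to the right, so the estimates have a triangular structure and can be closed from left to right. Related combinations of the two tools were used for a single soliton in \cite{MT,CM}.

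The Toda energy then yields polynomial decay and the admissibility of the signs. For admissible signs, $\cF$ is the gradient of a convex function, so the distance between two solutions of \eqref{eq:toda} is a convex function of time. A perturbed version of this classical fact gives both the asymptotics and the uniqueness. Existence follows by backward integration, compactness and a topological argument, in the spirit of \cite{Martel05,CMM,JL}.

Section~\ref{sec:linear} treats the linearization around one soliton, and Section~\ref{sec:led} contains the local energy decay estimate. The modulation equations are derived in Section~\ref{sec:mod}. Theorem~\ref{thm:asym} is proved in Section~\ref{sec:dyn} and Theorem~\ref{thm:classif} in Section~\ref{sec:unique}.

\subsection{Notation}
We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and the scalar product of $L^2(\bR)$, and $t_+:=\max(t,0)$. The notation $A\asymp B$ means $A\lesssim B\lesssim A$. Implicit constants may depend on $f$, on $\bs c$ and on the parameters $M$ and $\theta$ introduced below. They never depend on $\delta$ or on the time interval.

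\section{Analysis of the linearized equation}
\label{sec:linear}
\subsection{Known facts}
By a solution we mean one given by the local theory of Kenig, Ponce and Vega \cite[Theorem 2.1 and its proof]{KPV}; see \cite[Remark 3]{MM08} for general $f\in C^3$. The time of existence is bounded below in terms of the $H^1$ norm, and the flow is continuous in $H^1$. The norm used in the contraction argument contains $\|\px u\|_{L^4_tL^\infty_x}$, so that
\begin{equation}
\label{eq:strichartz}
\|\px u\|_{L^4([t,t+1];L^\infty)}\leq C\big(\|u\|_{L^\infty([t,t+1];H^1)}\big).
\end{equation}

\begin{lemma}
\label{lem:weak}
Let $u_n$ be solutions on $[t_0,T_n]$, with $T_n\to\infty$, uniformly bounded in $H^1$. Then there is a solution $u$ on $[t_0,\infty)$ such that, along a subsequence, $u_n(t)\rightharpoonup u(t)$ in $H^1$ for every $t$.
\end{lemma}
\begin{proof}
Since $\partial_tu_n$ is bounded in $H^{-2}$, a subsequence converges weakly for every $t$, and locally uniformly in $(t,x)$. The limit $u\in L^\infty_tH^1$ solves \eqref{eq:kdv} in distributions, and $\px u\in L^4_\loc L^\infty$ by \eqref{eq:strichartz}. Let $\wt u$ be the solution with $\wt u(t_0)=u(t_0)$, and $w:=u-\wt u$. Then $\partial_tw+\px(\px^2w+qw)=0$ with $q:=\int_0^1f'(\wt u+\tau w)\ud\tau$. Hence $(\|w\|^2)'=-\int w^2\px q$. As $\px q\in L^1_\loc L^\infty$, we get $w=0$. In particular $\wt u$ is bounded in $H^1$, hence global.
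\end{proof}

Let $L_v:=-\px^2+v-f'(Q_v)$. We take the following facts from \cite[Section 2]{J}. We have $L_v\px Q_v=0$ and $L_v\wt Q_v=-Q_v$. The operator $L_v$ has exactly one negative eigenvalue, which is simple, and its kernel is spanned by $\px Q_v$. Locally uniformly in $v$,
\begin{equation}
\label{eq:Qasym}
|\px^jQ_v(x)|\lesssim\eee^{-\sqrt v|x|},\qquad\big|\px^jQ_v(x)-k_0(v)v^{j/2}\eee^{\sqrt vx}\big|\lesssim\eee^{2\sqrt vx}\qquad(x\in\bR,\ j\leq2),
\end{equation}
and $k_0$ is continuous. If $d(c)<0$, there exist $\nu_c>0$ and functions $\cY_c,\alpha_c$, which decay exponentially together with three derivatives, such that
\begin{equation}
\label{eq:Yalpha}
\px L_c\cY_c=-\nu_c\cY_c,\qquad L_c\px\alpha_c=\nu_c\alpha_c,\qquad\la\alpha_c,\cY_c\ra=1,\qquad\la\alpha_c,\px Q_c\ra=0 .
\end{equation}
They are denoted $\cY^-,\alpha^-$ in \cite{J}; the existence of $\cY_c$ is due to \cite{PW92}. If $d(c)>0$, we set $\cY_c=\alpha_c=0$.

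The operator $L_c$ is invertible on even functions with the weight $\eee^{\vartheta\sqrt c|x|}$, for any $0<\vartheta<1$. The implicit function theorem and the equation of $Q_v$ therefore give, for $v$ close to $c$,
\begin{equation}
\label{eq:Qder}
|\px^i\partial_v^jQ_v(x)|\lesssim\eee^{-\vartheta\sqrt c|x|}\qquad(j\leq2,\ i+j\leq5).
\end{equation}

We fix two small constants. The first, $\gamma>0$, is such that $10\gamma\leq\sqrt{c_1}$ and all the $\cY_{c_k},\alpha_{c_k}$ are $O(\eee^{-10\gamma|x|})$ together with three derivatives. The second, $b>0$, is such that $2b\leq\nu_{c_k}$ whenever $d_k<0$, and $2b\leq\gamma(c_{k+1}-c_k)$ whenever $c_k<c_{k+1}$.

\subsection{Backward decay in a weighted space}
Let $c$ be one of the speeds $c_k$. We drop it from the notation and set
\[
X^j:=\{z:\eee^{-\gamma x/2}z\in H^j\},\qquad X:=X^0,\qquad B:=-\px L=B_0+\px(f'(Q)\,\cdot\,),\qquad B_0:=\px^3-c\px .
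\]
The operator $B$ generates the backward linearized flow. After conjugation by the weight, the symbol of $B_0$ has real part $-\frac{3\gamma}2\xi^2-\frac\gamma2(c-\frac{\gamma^2}4)$. Thus $\eee^{\tau B_0}$ decays exponentially on $X$, and maps $X^{-1}$ to $X$ with norm $\lesssim\tau^{-1/2}$. By Duhamel's formula and Gronwall's lemma, $B$ generates a strongly continuous semigroup on $X$, with domain $X^3$ and with the same smoothing bound for $\tau\leq1$.

For $\tau>0$, the operator $\eee^{\tau B_0}\px(f'(Q)\,\cdot\,)$ is compact on $X$. Indeed, it is conjugate to the product of a Fourier multiplier and a function which both vanish at infinity. Hence $\eee^{\tau B}-\eee^{\tau B_0}$ is compact, and the semigroup $\eee^{\tau B}$ is quasi-compact. By \cite[Theorem V.3.7]{EN}, there is an invariant decomposition
\begin{equation}
\label{eq:splitting}
X=X_0\oplus X_-,
\end{equation}
where $\eee^{\tau B}$ decays exponentially on $X_-$, and $X_0$ is the finite-dimensional space spanned by the generalized eigenfunctions with eigenvalues in $\{\Re\lambda\geq0\}$.

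\begin{lemma}
\label{lem:spectrum}
We have $X_0=\spn(\px Q,\wt Q,\cY)$.
\end{lemma}
\begin{proof}
One inclusion follows from $B\px Q=0$, $B\wt Q=\px Q$ and \eqref{eq:Yalpha}.

Let $\Re\lambda\geq0$. The polynomial $m^3-cm-\lambda$ has no root with $0<\Re m<\sqrt c$. It has an imaginary root $i\xi$ only if $\Re\lambda=0$, and this root is then unique and simple. So the inverse of $B_0-\lambda$ on $X$ is the convolution with an exponentially decaying kernel, to which a multiple of $\eee^{i\xi x}\mathbf 1_{x>0}$ must be added if $\Re\lambda=0$. Note also that $\px(f'(Q)z)$ decays exponentially for every $z\in X^3$.

\emph{Eigenvalues with $\Re\lambda>0$.} Let $X_+$ be the real space spanned by the corresponding generalized eigenfunctions. By the above and induction along Jordan chains, $X_+\subset H^3$. On $X_+$, the quantities $\la Lz,z\ra$ and $\la z,Q\ra$ are preserved by $\eee^{\tau B}$. Letting $\tau\to-\infty$, we see that they vanish. It follows that, for $z\in X_+\oplus\bR\px Q$ and $\mu\in\bR$,
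\[
\la L(z+\mu\wt Q),z+\mu\wt Q\ra=-\mu^2d(c).
\]
A space on which the form of $L$ is non-positive has dimension at most $2$. Hence $X_+=\{0\}$ if $d(c)>0$, and $X_+=\bR\cY$ if $d(c)<0$.

\emph{Eigenvalues with $\Re\lambda=0$.} Let $Bz=\lambda z$, with $z$ complex-valued. Up to errors which decay exponentially with three derivatives, $z$ equals $0$ near $-\infty$ and $C\eee^{i\xi x}$ near $+\infty$, where $\lambda=-i\xi(\xi^2+c)$. The function $y:=Lz$ satisfies $\px y=-\lambda z$, and therefore
\[
|y|^2-2\Re(\lambda z\,\px\bar z)
\]
is constant. Its limits at $-\infty$ and $+\infty$ are $0$ and $|C|^2(\xi^2+c)(3\xi^2+c)$. So $C=0$ and $z$ decays exponentially.

Suppose that $\lambda\neq0$, and let $\varphi:=-\px Q/Q$. The relation $L\px Q=0$ reads $(c-f'(Q))\varphi=\varphi^3-3\varphi\px\varphi+\px^2\varphi$. Integrating by parts, we obtain the identity of \cite[Section 3.1]{MM08}:
\[
-\Re\int_\bR\varphi\,\bar y\,L\px y\ud x=\frac32\int_\bR\Big|\px\Big(\frac yQ\Big)\Big|^2Q^2\,\px\varphi\ud x .
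\]
The left side vanishes, since $L\px y=-\lambda y$. The function $Q^2\px\varphi=Qf(Q)-2F(Q)$ is non-negative by convexity of $f$. It is positive near $x=0$, because $\px^2Q(0)<0$. Thus $y$ is a multiple of $Q$ near $0$, and there $\lambda y=-L\px y=0$. So $z$ vanishes near $0$, hence everywhere by uniqueness for ordinary differential equations.

If $\lambda=0$, then $Lz=0$, so $z$ is a multiple of $\px Q$. The Jordan chain stops at $\wt Q$, because $\la Bz,Q\ra=0$ for all $z\in X^3$, whereas $\la\wt Q,Q\ra\neq0$.
\end{proof}

\begin{lemma}
\label{lem:one}
Let $z\in C([t,T];X)$ solve $\partial_tz=\px Lz+\lambda\px Q+h$, where $\lambda\in L^2(t,T)$ and $h\in L^2((t,T);X^{-1})$. Then
\[
\int_t^T\|z\|_X^2\lesssim\|z(T)\|_X^2+\int_t^T\big(\|h\|_{X^{-1}}^2+\la z,Q\ra^2+\la z,\px Q\ra^2+\la z,\alpha\ra^2\big).
\]
\end{lemma}
\begin{proof}
Let $\Pi$ be the projection on $X_-$ given by \eqref{eq:splitting}. We have $\Pi\px Q=0$, and $\|\Pi\eee^{\tau B}\|_{X^{-1}\to X}$ is integrable on $(0,\infty)$. Duhamel's formula from time $T$ and Young's inequality give
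\[
\int_t^T\|\Pi z\|_X^2\lesssim\|z(T)\|_X^2+\int_t^T\|h\|_{X^{-1}}^2 .
\]
The pairings with $Q$, $\alpha$ and $\px Q$ are bounded on $X$. An element of $X_0$ annihilated by all three is zero. Indeed, since $\la\cY,Q\ra=0$, they remove successively its components along $\wt Q$, $\cY$ and $\px Q$. Hence $\|z\|_X\lesssim\|\Pi z\|_X+|\la z,Q\ra|+|\la z,\px Q\ra|+|\la z,\alpha\ra|$.
\end{proof}

The last argument also shows that $Q$, $\px Q$ and $\alpha$ are linearly independent when $d(c)<0$.

\section{Local energy decay near a multi-soliton}
\label{sec:led}
Given positions $\bs x$, we write
\begin{gather*}
S_k:=\sigma_kQ_{c_k}(\cdot-x_k),\qquad\alpha_k:=\alpha_{c_k}(\cdot-x_k),\qquad V:=\sum_kf'(S_k),\\
\omega_k:=\eee^{-\gamma|\cdot-x_k|},\qquad\omega:=\sum_k\omega_k,\qquad\|w\|_\loc:=\|\omega w\|,\qquad\|h\|_*:=\|h/\omega\| .
\end{gather*}
The next estimate will be applied twice: to the error term of a solution, with $\zeta=0$, and to the difference of two error terms.

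\begin{proposition}
\label{prop:led}
Let $M\geq1$, and let $\delta>0$ be small enough depending on $M$. On a compact interval $[t_0,T]$, let $\bs x$ be of class $C^1$, with $|x_k'-c_k|\leq M\delta$ and $\ell_k\geq1/\delta$. Let $w,\zeta\in C_tH^1$, $h_0,h_1\in C_tL^2$, and let $\lambda_k$ and $s\geq0$ be continuous functions of time. Assume that
\begin{equation}
\label{eq:w}
\partial_tw+\px\big(\px^2w+Vw+f(\zeta+w)-f(\zeta)\big)=\sum_k\lambda_k\px S_k+h_0+\px h_1,
\end{equation}
and that, for all $k$ and all times,
\begin{gather}
\|w\|_{L^\infty}+\|\zeta\|_{L^\infty}\leq M\delta,\qquad\int_{t_0}^T\|\px\zeta\|_{L^\infty}\big(\|w\|_{L^\infty}+\|\zeta\|_{L^\infty}\big)\leq M,\label{eq:H1}\\
\|h_0\|_*+\|h_1\|_*+|\la w,S_k\ra|+|\la w,\px S_k\ra|\leq M(\delta\|w\|_\loc+s),\qquad|\lambda_k|\leq M(\|w\|_\loc+s).\label{eq:H2}
\end{gather}
Put $a_k:=\la w,\alpha_k\ra$, and let $s_T\geq0$ be a number such that $\|w(T)\|\leq M|\bs a(T)|+s_T$. Then, for all $t\in[t_0,T]$,
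\begin{equation}
\label{eq:led}
\|w(t)\|^2+\int_t^T\|w\|_\loc^2\lesssim\eee^{-b(t-t_0)}|\bs a(t_0)|^2+s_T^2+\int_{t_0}^T\eee^{-b(t-\tau)_+}s(\tau)^2\ud\tau .
\end{equation}
\end{proposition}
\begin{proof}
Fix $t$. For $1\leq k\leq K$ and $y\in\bR$, let
\begin{gather*}
Z_0:=\|w(T)\|^2+\int_t^T(s^2+|\bs a|^2),\qquad Z_k:=\int_t^T\|\omega_kw\|^2,\qquad Z:=\sum_{k=0}^KZ_k,\\
\cE_k(y):=\int_t^T\!\!\int_\bR\eee^{-2\gamma|x-x_k(\tau)-y|}\big(w^2+(\px w)^2\big)\ud x\ud\tau .
\end{gather*}
In the first three steps we prove that $\|w(t)\|^2+Z\lesssim Z_0$.

\emph{Step 1: monotonicity.} Let $\psi(\tau,x):=(1+\eee^{2\gamma(x-x_k(\tau)-y)})^{-1}$. Then
\[
-\px\psi\asymp\eee^{-2\gamma|x-x_k-y|},\qquad|\px^3\psi|\leq4\gamma^2|\px\psi|,\qquad\psi+|\px\psi|\lesssim\psi(x_j)\,\omega_j^{-2}\quad\text{for all }j.
\]
With $N:=f(\zeta+w)-f(\zeta)$, we have Kato's identity, which is justified by mollifying in $x$:
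\begin{align*}
\frac{\mathrm d}{\mathrm d\tau}\int\psi w^2={}&\int\Big({-3}\px\psi\,(\px w)^2+(\px^3\psi-x_k'\px\psi)w^2\Big)-2\int\psi w\,\px N\\
&+2\int\px(\psi w)(Vw-h_1)+2\int\psi w\Big(h_0+\sum_j\lambda_j\px S_j\Big).
\end{align*}
The first integral is $\gtrsim\int|\px\psi|(w^2+(\px w)^2)$. For the second one, put $\wt N:=F(\zeta+w)-F(\zeta)-f(\zeta)w$, so that
\[
w\,\px N=\px(wN-\wt N)+(N-f'(\zeta)w)\,\px\zeta .
\]
Since $f'(0)=f''(0)=0$, we have $|wN|+|\wt N|\lesssim\delta^2w^2$ and $|N-f'(\zeta)w|\lesssim(|\zeta|+|w|)w^2$. The first contribution is absorbed by the positive term. The second is handled by Gronwall's lemma and \eqref{eq:H1}. By \eqref{eq:H2}, the second line of Kato's identity is bounded by a constant times
\[
\Omega:=\big(\|w\|_\loc+\|\px w\|_\loc+s\big)\Big(\delta\|w\|_\loc+s+\sum_{j=1}^K\psi(x_j)\|\omega_jw\|\Big).
\]
Integrating from $t$ to $T$, we get, uniformly in $y$,
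\begin{equation}
\label{eq:kato}
\int\psi(t)w(t)^2+\cE_k(y)\lesssim\|w(T)\|^2+\int_t^T\Omega .
\end{equation}
Take $y=0$ and sum over $k$. Young's inequality gives $\int_t^T\|\px w\|_\loc^2\lesssim Z$. Inserting this in \eqref{eq:kato}, and letting $y\to+\infty$ to recover the $L^2$ norm, we obtain
\begin{equation}
\label{eq:flux-all}
\|w(t)\|^2+\sup_y\cE_k(y)\lesssim Z .
\end{equation}
If $y=-A<0$, then $\psi(x_j)\leq\eee^{-2\gamma A}$ for all $j\geq k$, so \eqref{eq:kato} gives the better bound
\begin{equation}
\label{eq:flux-left}
\cE_k(-A)\lesssim(\eee^{-2\gamma A}+\delta)Z+Z^{\frac12}\Big(\sum_{j=0}^{k-1}Z_j\Big)^{\frac12}.
\end{equation}

\emph{Step 2: estimate near one soliton.} Let $A\geq1$ be an integer. Constants which depend on $A$ are denoted $C_A$. Let $\chi$ be a cut-off equal to $1$ on $[-A,A]$ and supported in $[-A-1,A+1]$, with derivatives bounded independently of $A$. Set $\wt w(\tau,x):=w(\tau,x+x_k(\tau))$ and $z:=\chi\wt w$. With $Q=Q_{c_k}$ and $L=L_{c_k}$, we have
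\[
\partial_tz=\px Lz+\sigma_k\lambda_k\px Q+h,\qquad h=[\chi,\px L]\wt w-\sigma_k\lambda_k(1-\chi)\px Q+\wt h .
\]
Here $\wt h$ gathers, multiplied by $\chi$, the term $(x_k'-c_k)\px\wt w$ and the contributions of $N$, $h_0$, $h_1$ and the solitons $j\neq k$. Thus $\|\wt h\|_{X^{-1}}\leq C_A(\delta\|w\|_\loc+s)$. The commutator is an operator of order two with coefficients supported in $A\leq|x|\leq A+1$. Therefore
\[
\int_t^T\|h\|_{X^{-1}}^2\lesssim\eee^{\gamma A}\cE_k(-A)+\eee^{-\gamma A}\cE_k(A)+\eee^{-\gamma A}Z+C_A(\delta Z+Z_0).
\]
Up to signs and errors $O(\eee^{-\gamma A}\|w\|_\loc)$, the pairings of $z$ with $Q$, $\px Q$, $\alpha_{c_k}$ are those of $w$ with $S_k$, $\px S_k$, $\alpha_k$. Moreover, $\|z(T)\|_X^2\leq C_AZ_0$ and
\[
Z_k\lesssim\int_t^T\|z\|_X^2+\sum_{y\in\mathbb Z,\ |y|\geq A}\eee^{-2\gamma|y|}\cE_k(y).
\]
We apply Lemma~\ref{lem:one} and use \eqref{eq:H2}, \eqref{eq:flux-all} and \eqref{eq:flux-left}. This gives, for all $A$ and $1\leq k\leq K$,
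\begin{equation}
\label{eq:triangular}
Z_k\leq C\eee^{-\gamma A}Z+C_A\bigg(\delta Z+Z^{\frac12}\Big(\sum_{j=0}^{k-1}Z_j\Big)^{\frac12}\bigg).
\end{equation}

\emph{Step 3: induction from left to right.} We claim that $Z\lesssim Z_0$ for small $\delta$. Otherwise, there would be a sequence of data, with the same $M$, along which $\delta\to0$ and $Z_0/Z\to0$. If $Z_j/Z\to0$ for all $j<k$, then \eqref{eq:triangular} gives $\limsup Z_k/Z\leq C\eee^{-\gamma A}$ for every $A$, so $Z_k/Z\to0$. All the ratios $Z_k/Z$ would tend to zero, although their sum is $1$. This proves the claim. With $Y(t):=\int_t^T\|w\|_\loc^2$, we conclude from \eqref{eq:flux-all} that
\begin{equation}
\label{eq:led0}
\|w(t)\|^2+Y(t)\lesssim\|w(T)\|^2+\int_t^T(s^2+|\bs a|^2).
\end{equation}

\emph{Step 4: the exponential modes.} Pair \eqref{eq:w} with $\alpha_k$, where $d_k<0$. By \eqref{eq:Yalpha}, the term containing $\lambda_k$ disappears, and $|a_k'+\nu_{c_k}a_k|\lesssim\delta\|w\|_\loc+s$. Hence, for some constant $C_1$,
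\begin{equation}
\label{eq:a-ode}
(|\bs a|^2)'\leq-2b|\bs a|^2+C_1(\delta^2\|w\|_\loc^2+s^2).
\end{equation}
Let $\Sigma(t):=s_T^2+\int_t^Ts^2$. Integrating \eqref{eq:a-ode}, we find $|\bs a(T)|^2+\int_t^T|\bs a|^2\lesssim|\bs a(t)|^2+\delta^2Y(t)+\Sigma(t)$. So \eqref{eq:led0} becomes
\begin{equation}
\label{eq:led1}
\|w(t)\|^2+Y(t)\lesssim|\bs a(t)|^2+\Sigma(t).
\end{equation}
For small $\delta$, the function $\Upsilon:=|\bs a|^2+C_1\delta^2Y$ thus satisfies $\Upsilon\leq2|\bs a|^2+\Sigma$. By \eqref{eq:a-ode}, $\Upsilon'\leq-b\Upsilon+b\Sigma+C_1s^2$. Integrating from $t_0$ and using Fubini's theorem, we bound $\Upsilon(t)$ by a constant times the right side of \eqref{eq:led}. Now \eqref{eq:led} follows from \eqref{eq:led1}.
\end{proof}

\section{Modulation near a multi-soliton}
\label{sec:mod}
\subsection{Definition of the parameters}
Since $d_k\neq0$, the implicit function theorem has the following standard consequences for small $\delta$; see for instance \cite{MMT}. The decomposition \eqref{eq:decomp} is unique and depends continuously on $u$. The set $\cU_\delta$ is open and contains the closure of $\cU_{\delta/2}$. Along a solution, $\Gamma$ is of class $C^1$. A pure multi-soliton belongs to $\cU_\delta$ for large $t$, and satisfies $\bs v\to\bs c$ and $\|\eps\|_{H^1}\to0$. The positions in \eqref{eq:decomp} and in \eqref{eq:pure} then differ by $o(1)$. From now on, $\bs x$ denotes the former.

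Fix $\theta\in[\frac9{10},1)$. In what follows, $\delta$ is small depending on $\theta$. On $\cP_\delta$ we define $\bs\mu:=\bs v-\bs c$ and
\[
\rho:=\sum_{k\in\cG}\eee^{-\frac{1+\theta}2\sqrt{c_k}\,\ell_k},\qquad\rho_*:=\sum_{1\leq k<K,\ k\notin\cG}\eee^{-\gamma\ell_k},\qquad r:=\|\eps\|_\loc+\rho+\rho_* .
\]
For $j\in\{1,2\}$, the symbol $\cO_j$ stands for a $C^1$ function $A$ on $\cP_\delta$ such that
\[
|A|+|\partial_\Gamma A|\lesssim r^j,\qquad|\partial_\eps A\cdot w|\lesssim r^{j-1}\|w\|_\loc .
\]
The derivative bounds will only be needed in Section~\ref{sec:unique}. Note that $\cO_1\cO_1=\cO_2$.

By \eqref{eq:Qder}, $R_k$ and all its derivatives that occur below are bounded by a constant times
\[
m_k:=\eee^{-\frac{3+\theta}4\sqrt{c_k}|\cdot-x_k|}\leq\omega_k^9 .
\]
For $j\neq k$, we have
\begin{equation}
\label{eq:mm}
\|m_jm_k\|_{L^1\cap L^\infty}\lesssim\begin{cases}\rho&\text{if }\{j,k\}=\{i,i+1\}\text{ with }i\in\cG,\\ \rho^2+\rho_*&\text{otherwise.}\end{cases}
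\end{equation}
We will also use the function $\Theta(y,z):=f(y+z)-f(y)-f(z)-f'(y)z$. On bounded sets,
\begin{equation}
\label{eq:Theta}
|\Theta|\lesssim|y|z^2,\qquad|\partial_y\Theta|\lesssim z^2,\qquad|\partial_z\Theta|\lesssim|yz| .
\end{equation}

\subsection{Computation of the interaction force}
Let
\[
\Phi:=f(U)-\sum_kf(R_k),\qquad I_{kj}:=\la f(R_k),\px R_j\ra .
\]
Since $|f''(y)|\lesssim|y|$, we have $|\Phi|+|\partial_\Gamma\Phi|\lesssim\sum_{i\neq j}m_i^2m_j$.

A priori, $|\bs\mu|\ell_k$ need not be small, so the true force need not be comparable to $G_k$. For this reason we introduce, for $k\in\cG$, the following functions of $(\ell_k,v_k,v_{k+1})$:
\begin{align*}
W_k&:=\frac{\sigma_k\sigma_{k+1}}{2|d_k|}\big(\la f(R_k),R_{k+1}\ra+\la f(R_{k+1}),R_k\ra\big),\\
g_k&:=-\partial_{\ell_k}W_k=\frac{\sigma_k\sigma_{k+1}}{2|d_k|}\big(I_{k,k+1}-I_{k+1,k}\big).
\end{align*}
We set $W_k=g_k=0$ for $k\notin\cG$, and $g:=\sum_kg_k$.

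\begin{lemma}
\label{lem:force}
The following estimates hold on $\cP_\delta$.
\begin{enumerate}[(i)]
\item $\la\Phi,\px R_k\ra=-\sum_{j\neq k}I_{kj}+\cO_2$.
\item For $k\in\cG$, $W_k\asymp g_k\asymp\eee^{-\sqrt{v_k}\ell_k}+\eee^{-\sqrt{v_{k+1}}\ell_k}$. In particular, $g\lesssim\rho\lesssim g^\theta$.
\item For $k\in\cG$, both $I_{k,k+1}$ and $-I_{k+1,k}$ are of the form $\sigma_k\sigma_{k+1}|d_k|G_k+A$, where
\[
|A|+|\partial_{\bs x}A|\lesssim\rho^2+|\bs\mu|\rho,\qquad|\partial_{\bs v}A|\lesssim\rho .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) With $U_k:=U-R_k$, we have
\[
\Phi=f'(R_k)U_k+\Theta(R_k,U_k)+\Big(f(U_k)-\sum_{j\neq k}f(R_j)\Big).
\]
The first term gives $-\sum_{j\neq k}I_{kj}$ after an integration by parts. The products of the other two with $\px R_k$ are bounded, together with their derivatives in $\Gamma$, by sums of terms $m_k^2m_j^2$ and $m_i^2m_jm_k$ with distinct indices. By \eqref{eq:mm}, their integrals are $\lesssim(\rho+\rho_*)^2$.

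(ii) Let $v,\wt v$ be close to $c=c_k$, and $j\leq2$. Since $f(Q_v)\lesssim\eee^{-3\sqrt v|x|}$, \eqref{eq:Qasym} yields
\begin{equation}
\label{eq:overlap}
\la f(Q_v),\px^jQ_{\wt v}(\cdot-\ell)\ra=k_0(\wt v)\,\wt v^{\,j/2}\eee^{-\sqrt{\wt v}\ell}\int_\bR f(Q_v)\eee^{\sqrt{\wt v}x}\ud x+O\big(\eee^{-2\sqrt{\wt v}\ell}\big).
\end{equation}
The last integral lies between two positive constants. As $Q_v$ is even, (ii) follows from the cases $j=0,1$.

(iii) Integrating by parts, we find
\[
\int_\bR f(Q_c)\eee^{\sqrt cx}\ud x=\int_\bR(cQ_c-\px^2Q_c)\eee^{\sqrt cx}\ud x=2\sqrt c\,k_0(c).
\]
Also, $|d_k|G_k=2c\,k_0(c)^2\eee^{-\sqrt c\ell_k}$. So \eqref{eq:overlap} with $j=1,2$ gives $|A|+|\partial_{\bs x}A|\lesssim\rho^2$ when $\bs\mu=0$. Finally, $|\partial_{\bs v}A|+|\partial_{\bs v}\partial_{\bs x}A|\lesssim\rho$ by \eqref{eq:mm}.
\end{proof}

\subsection{Modulation equations}
We define the corrected momenta
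\begin{equation}
\label{eq:pk}
p_k:=\frac{\la R_k,U\ra-\|Q_{c_k}\|^2}{2d_k}=\mu_k+O(\mu_k^2+\rho+\rho_*).
\end{equation}

\begin{lemma}
\label{lem:mod}
There are functions $\bs\lambda$, $\cR$, $h_0$, $h_1$ of $(\Gamma,\eps)\in\cP_\delta$ such that every solution with values in $\cU_\delta$ satisfies
\begin{gather}
\bs x'=\bs v+\bs\lambda,\qquad\bs v'=\cF(\bs x)+\cR,\label{eq:mod}\\
p_k'=\iota_kg_k-\iota_{k-1}g_{k-1}+O(r^2+\rho_*),\label{eq:dpk}\\
\partial_t\eps+\px\big(\px^2\eps+V\eps+f(\eps)\big)=\sum_k\lambda_k\px S_k+h_0+\px h_1 .\label{eq:eps}
\end{gather}
Moreover, $\lambda_k=\cO_1$ and, for $i\in\{0,1\}$,
\begin{gather}
|\cR|+|\partial_{\bs x}\cR|\lesssim r^2+\rho_*+|\bs\mu|\rho,\qquad|\partial_{\bs v}\cR|\lesssim r^2+\rho_*+\rho,\qquad|\partial_\eps\cR\cdot w|\lesssim r\|w\|_\loc,\label{eq:R}\\
\|h_i\|_*\lesssim\delta\|\eps\|_\loc+\rho+\rho_*,\qquad\|\partial_\Gamma h_i\|_*\lesssim r,\qquad\|\partial_\eps h_i\cdot w\|_*\lesssim\delta\|w\|_\loc .\label{eq:h}
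\end{gather}
\end{lemma}
\begin{proof}
Put $\lambda_k:=x_k'-v_k$ and $\wt R_k:=\partial_{v_k}R_k$. Then
\begin{equation}
\label{eq:eps0}
\partial_t\eps+\px\big(\px^2\eps+f(U+\eps)-f(U)+\Phi\big)=\sum_j(\lambda_j\px R_j-v_j'\wt R_j).
\end{equation}
Let $Y\in\{\px R_k,R_k\}$ and $L_k:=-\px^2+v_k-f'(R_k)$. Differentiating $\la\eps,Y\ra=0$ in time, we obtain
\begin{equation}
\label{eq:system}
\sum_j\la v_j'\wt R_j-\lambda_j\px R_j,Y\ra+\la\eps,\lambda_k\px Y-v_k'\partial_{v_k}Y\ra=-\la\eps,L_k\px Y\ra+\la\Phi+N_k,\px Y\ra,
\end{equation}
where $N_k:=\Theta(U,\eps)+f(\eps)+(f'(U)-f'(R_k))\eps$. The function $f'(U)-f'(R_k)$ and its derivatives in $\Gamma$ are $\lesssim\omega\sum_{j\neq k}m_j$. Together with \eqref{eq:mm} and \eqref{eq:Theta}, this gives $\la N_k,\px Y\ra=\cO_2$.

We view \eqref{eq:system} as a linear system for $(\bs\lambda,\bs v')$, whose coefficients are defined on all of $\cP_\delta$. Up to $\cO_1$, its matrix is diagonal, with entries $-\|\px Q_{v_k}\|^2$ and $d(v_k)$. Its right side is $\cO_1$. Solving it defines $\bs\lambda$ and $\bs v'$ as $\cO_1$ functions on $\cP_\delta$. Since $L_k\px R_k=0$, the equation with $Y=R_k$ and Lemma~\ref{lem:force}(i) give
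\begin{equation}
\label{eq:dv}
d(v_k)v_k'=-\sum_{j\neq k}I_{kj}+\cO_2 .
\end{equation}
Now \eqref{eq:R} follows from Lemma~\ref{lem:force}(iii) for neighbors in the same cluster, and from \eqref{eq:mm} for the other pairs.

The equation of $Q_v$ implies $I_{kj}+I_{jk}=(v_k-v_j)\la R_k,\px R_j\ra$. Hence $\la R_k,R_j\ra'=I_{kj}+I_{jk}+O(r^2)$ for $j\neq k$. Combined with \eqref{eq:dv}, this gives
\[
d_kp_k'=-\frac12\sum_{j\neq k}(I_{kj}-I_{jk})+O(r^2),
\]
and \eqref{eq:dpk} follows from \eqref{eq:mm}.

Finally, \eqref{eq:eps0} takes the form \eqref{eq:eps} with
\[
h_0:=\sum_k\big(\lambda_k\px(R_k-S_k)-v_k'\wt R_k\big),\qquad h_1:=-\Phi-\Theta(U,\eps)-(f'(U)-V)\eps .
\]
We have $|\px(R_k-S_k)|+|f'(U)-V|\lesssim\delta\omega^2$ and $r\lesssim\delta$. Thus \eqref{eq:h} follows from \eqref{eq:mm}, \eqref{eq:Theta} and \eqref{eq:dv}.
\end{proof}

\section{Dynamics of the reduced system}
\label{sec:dyn}
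\subsection{A priori bounds}
We treat at once the pure multi-solitons and the solutions on finite intervals which will serve to construct them. Since the equation is autonomous, we are free to choose the initial time, and we use it to measure the size of the data.

\begin{proposition}
\label{prop:apriori}
Let $\delta$ be small enough and $\delta^{-1/4}\leq t_0\leq T\leq\infty$. Let $u$ be a solution on $[t_0,T]\cap\bR$ with values in $\cU_\delta$, such that
\begin{equation}
\label{eq:init}
|\bs a(t_0)|+\sum_{k=1}^{K-1}\eee^{-\gamma\ell_k(t_0)}\leq t_0^{-3}.
\end{equation}
Assume that one of the following holds.
\begin{enumerate}[(A)]
\item $T=\infty$ and $u$ is a pure multi-soliton.
\item $T<\infty$, the signs are admissible, $\bs v(T)=\bs c$, and $\eps(T)$ is a linear combination of the functions $S_k(T)$, $\px S_k(T)$, $\alpha_k(T)$.
\end{enumerate}
Then the signs are admissible and, for all $t$,
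\begin{equation}
\label{eq:apriori}
\begin{gathered}
|\bs\mu|^2+\sum_kG_k\lesssim t^{-2},\qquad\rho_*\leq t^{-3},\qquad\rho+\|\eps\|_{H^1}^2\lesssim t^{-2\theta},\\
\|\eps(t)\|^2+\int_t^Tr^2\lesssim t^{1-4\theta}.
\end{gathered}
\end{equation}
\end{proposition}

Note that \eqref{eq:init} holds automatically if $t_0=\delta^{-1/4}$.

\begin{proof}
\emph{Step 1: the force is integrable.} By the choice of $b$, we have $\rho_*'\leq-b\rho_*$. As $t_0$ is large,
\begin{equation}
\label{eq:exp-poly}
\eee^{-b(t-t_0)}\leq(t_0/t)^3\qquad\text{for }t\geq t_0 .
\end{equation}
Hence $\rho_*\leq t^{-3}$ and $\int_t^T\rho_*\lesssim t^{-3}$.

We apply Proposition~\ref{prop:led} to \eqref{eq:eps} on an interval $[t_0,T']$, with $w=\eps$, $\zeta=0$ and $s:=\rho+t^{-3}$. Its hypotheses follow from Lemma~\ref{lem:mod} and the orthogonality conditions, with $M$ independent of $\delta$. In case (A), $T'$ is any finite time and $s_{T'}:=\|\eps(T')\|$. In case (B), the Gram matrix of the non-zero functions among $S_k,\px S_k,\alpha_k$ is uniformly invertible, so
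\begin{equation}
\label{eq:final}
\|\eps(T)\|_{H^1}\lesssim|\bs a(T)|\lesssim\|\eps(T)\|.
\end{equation}
We can thus take $T'=T$ and $s_{T'}=0$. Since $|\rho'|\lesssim\delta\rho$, we have $|s'|\leq\frac b4s$, and therefore $\int_{t_0}^t\eee^{-b(t-\tau)}s(\tau)^2\ud\tau\lesssim s(t)^2$. In both cases, we obtain
\begin{equation}
\label{eq:eps-by-rho}
\|\eps(t)\|^2+\int_t^{T'}(r^2+\rho_*)\lesssim s_{T'}^2+t^{-3}+\rho(t)^2+\int_t^{T'}\rho^2 .
\end{equation}
By \eqref{eq:dpk}, $(p_1+\dots+p_k)'=\iota_kg_k+O(r^2+\rho_*)$. Each $g_k$ is non-negative and $|p_j|\lesssim\delta$. Whatever the signs $\iota_k$ are, it follows that
\[
\int_{t_0}^{T'}g\lesssim\delta^{3/4}+\int_{t_0}^{T'}\rho^2 .
\]
The last term can be absorbed, since $\rho^2\lesssim g^{2\theta}\lesssim\delta g$. Thus $J(t):=\int_t^Tg\lesssim\delta^{3/4}$.

\emph{Step 2: the speeds.} Define
\[
\Lambda(t):=J(t)+\sup_{\tau\geq t}g(\tau)^{\frac12}+\frac1t,\qquad P_k(t):=\iota_k\int_t^Tg_k,\qquad\pi_k:=P_{k-1}-P_k .
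\]
The function $\Lambda$ is small and non-increasing. Since $P_0=0$, we have $|\bs\pi|\asymp J$. Lemma~\ref{lem:force}(ii) gives $\rho\lesssim\Lambda^{2\theta}$ and $\int_t^T\rho^2\lesssim\Lambda^{4\theta-2}J$. Letting $T'\to T$ in \eqref{eq:eps-by-rho}, we get
\begin{equation}
\label{eq:by-Lambda}
\rho+\rho_*\lesssim\Lambda^{2\theta},\qquad\|\eps(t)\|^2+\int_t^T(r^2+\rho_*)\lesssim\Lambda^{4\theta-1}.
\end{equation}
We integrate \eqref{eq:dpk} from $t$ to $T$. Using \eqref{eq:pk}, the condition $\bs\mu(T)=0$ (a limit in case (A)) and $4\theta-1\geq2\theta$, we find
\begin{equation}
\label{eq:mu-pi}
\mu_k=\pi_k+O(\Lambda^{2\theta}).
\end{equation}

\emph{Step 3: the Toda energy.} For $k\in\cG$, we have $\ell_k'=\pi_{k+1}-\pi_k+O(r+\Lambda^{2\theta})$. Also, $g+|\partial_{\bs v}W_k|\lesssim\rho\leq r$ and $|\bs v'|\lesssim r$. Hence
\[
W_k'=-g_k(\pi_{k+1}-\pi_k)+O(r^2+g\Lambda^{2\theta}).
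\]
With the convention $W_k(\infty)=g(\infty)=0$, this integrates to
\begin{equation}
\label{eq:W}
W_k(t)=W_k(T)+\int_t^Tg_k(\pi_{k+1}-\pi_k)+O(\Lambda(t)^{4\theta-1}).
\end{equation}
We draw two consequences. First, since $W_k\asymp g_k$ and both $J$ and $\Lambda$ are non-increasing,
\begin{equation}
\label{eq:sup-g}
\sup_{\tau\geq t}g(\tau)\lesssim g(T)+J(t)^2+\Lambda(t)^{4\theta-1}.
\end{equation}
Second, $(\frac12|\bs\pi|^2)'=-\sum_k\iota_kg_k(\pi_{k+1}-\pi_k)$. Multiplying \eqref{eq:W} by $\iota_k$ and summing, we get
\[
\sum_k\iota_kW_k(T)+\frac12|\bs\pi(t)|^2=\sum_k\iota_kW_k(t)+O(\Lambda(t)^{4\theta-1}).
\]
The first sum is zero in case (A), and comparable to $g(T)$ in case (B). Therefore
\begin{equation}
\label{eq:J2}
g(T)+J(t)^2\lesssim g(t)+\Lambda(t)^{4\theta-1}.
\end{equation}
Since $4\theta-1>2$ and $\Lambda$ is small, \eqref{eq:sup-g} and \eqref{eq:J2} imply
\begin{equation}
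\label{eq:key}
\Lambda^2\lesssim g+t^{-2}=-\wt J',\qquad\text{where }\wt J:=J+t^{-1}\leq\Lambda .
\end{equation}
By \eqref{eq:init}, $g(t_0)\lesssim t_0^{-3}$, so $\Lambda(t_0)\lesssim1/t_0$. By \eqref{eq:key}, $(1/\wt J)'\gtrsim1$, so $\wt J\lesssim1/t$. For $t\geq2t_0$, we deduce
\[
t\Lambda(t)^2\lesssim\int_{t/2}^t\Lambda^2\lesssim\wt J(t/2)\lesssim\frac1t .
\]
For $t\leq2t_0$, we use $\Lambda(t)\leq\Lambda(t_0)$. Thus $\Lambda\lesssim1/t$ for all $t$. Lemma~\ref{lem:force}(iii) gives $|G_k-g_k|\lesssim\rho^2+|\bs\mu|\rho$. In view of \eqref{eq:by-Lambda} and \eqref{eq:mu-pi}, all of \eqref{eq:apriori} is proved, except for the bound on $\px\eps$.

\emph{Step 4: the $H^1$ norm.} We have $\partial_vE(Q_v)=-v\,d(v)$ and $-\px^2U-f(U)=-\sum_kv_kR_k-\Phi$. Using the orthogonality conditions, we expand
\[
E(u(t))=\sum_kE(Q_{c_k})-\sum_kc_kd_k\mu_k+\frac12\|\px\eps\|^2+O\big(|\bs\mu|^2+\rho+\rho_*+\|\eps\|^2\big).
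\]
The sum of the $\pi_k$ over any cluster is zero. So \eqref{eq:mu-pi} gives
\[
E(u(t))=\sum_kE(Q_{c_k})+\frac12\|\px\eps(t)\|^2+O(t^{-2\theta}).
\]
We compare this with the same formula at time $T$, using \eqref{eq:final} in case (B). Conservation of energy yields $\|\px\eps(t)\|^2\lesssim t^{-2\theta}$.

\emph{Step 5: the signs.} Assume (A), and let $k\in\cG$ belong to a cluster of size $n$. Let $z_k:=\frac1n\sum_{j\leq k<i}(x_i-x_j)$, where $i$ and $j$ run over this cluster. Then $z_k\to+\infty$, and \eqref{eq:mu-pi} gives
\[
z_k'=P_k+O(r+t^{-2\theta}).
\]
By \eqref{eq:apriori} and the Cauchy-Schwarz inequality on dyadic intervals, $\int_t^\infty r\lesssim t^{1-2\theta}$. So the error term is integrable. If $\iota_k=-1$, then $P_k<0$ and $z_k$ is bounded above, a contradiction.
\end{proof}

In case (A), the bounds \eqref{eq:apriori} and Lemma~\ref{lem:mod} imply
\begin{equation}
\label{eq:errors}
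\int_t^\infty|\bs\lambda|+t\int_t^\infty|\cR|\lesssim t^{-\beta},\qquad\beta:=2\theta-1 .
\end{equation}

\subsection{A convexity lemma}
From now on, the signs are admissible. The matrix $\mathrm D\cF(\bs x)$ is then symmetric, and
\begin{equation}
\label{eq:hessian}
\bs y\cdot\mathrm D\cF(\bs x)\bs y=\sum_{k\in\cG}\sqrt{c_k}\,G_k(\bs x)(y_{k+1}-y_k)^2\geq0 .
\end{equation}
Suppose that two trajectories $\bs x(t)$ and $\bs x^\sharp(t)$ both satisfy $G_k\lesssim t^{-2}$. The same bound holds on the segment joining them, so
\begin{equation}
\label{eq:H}
\cF(\bs x)-\cF(\bs x^\sharp)=H(\bs x-\bs x^\sharp),\qquad0\leq H:=\int_0^1\mathrm D\cF\big(\bs x^\sharp+\tau(\bs x-\bs x^\sharp)\big)\ud\tau\lesssim t^{-2}.
\end{equation}

\begin{lemma}
\label{lem:convex}
Let $H(t)$, $t\geq t_0\geq1$, be a continuous family of symmetric matrices with $0\leq H\leq Mt^{-2}$. Let $\bs y,\bs q$ be $C^1$ functions such that $\bs q(t)\to0$ and
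\[
\bs y'=\bs q+\bs e_1,\qquad\bs q'=H\bs y+\bs e_2,\qquad\int_t^\infty|\bs e_1|+t\int_t^\infty|\bs e_2|\leq Nt^{-\beta}\quad\text{for }t\geq t_0 .
\]
\begin{enumerate}[(i)]
\item With $C=C(M,\beta)$, we have $|\bs y(t)|\leq|\bs y(t_0)|+CNt_0^{-\beta}$ and $t|\bs q(t)|\leq C(|\bs y(t_0)|+Nt_0^{-\beta})$.
\item If $H\geq ht^{-2}$ for large $t$, then $\bs y(t)=O(t^{-\beta'})$ for every $\beta'\in(0,\beta]$ with $\beta'(\beta'+1)<h$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bs z(t):=\bs y(t)+\int_t^\infty\big(\bs e_1(\tau)-\int_\tau^\infty\bs e_2\big)\ud\tau$. Then
\[
|\bs z-\bs y|\lesssim Nt^{-\beta},\qquad\bs z'=\bs q+\int_t^\infty\bs e_2\to0,\qquad\bs z''=H\bs y .
\]
On any interval where $H\geq ht^{-2}$ with $h\geq0$, convexity of the norm gives, in distributions,
\begin{equation}
\label{eq:subharm}
|\bs z|''\geq ht^{-2}|\bs z|-CNt^{-2-\beta}.
\end{equation}
Take first $h=0$. For a suitable $C'$, the function $|\bs z|+C'Nt^{-\beta}$ is convex. Its derivative tends to $0$, so it is non-increasing. This gives the bound on $\bs y$. The bound on $\bs q$ follows from $\bs z'(t)=-\int_t^\infty H\bs y$.

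For (ii), fix $t_1$ such that \eqref{eq:subharm} holds on $(t_1,\infty)$. If $C''$ is large, then $|\bs z|-C''t^{-\beta'}$ is negative at $t_1$, and convex on each subinterval of $(t_1,\infty)$ where it is positive. It is bounded by (i), so it is nowhere positive on $(t_1,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
Choose $\theta$ so that $\beta=2\theta-1$ is as close to $1$ as desired. A translation in time changes $\bs x^*$ by a vector constant on each cluster, plus $O(1/t)$. We may therefore assume that $u(t)\in\cU_\delta$ for all $t\geq t_0:=\delta^{-1/4}$. Proposition~\ref{prop:apriori} applies, so the signs are admissible.

Let $\bs y:=\bs x-\bs x^*$ and $\bs q:=\bs v-(\bs x^*)'$. By \eqref{eq:mod}, \eqref{eq:errors} and \eqref{eq:H}, these functions satisfy the hypotheses of Lemma~\ref{lem:convex}. In particular, $\bs y$ is bounded. Write $\bs y=\bs y^\parallel+\bs y^\perp$, where $\bs y^\parallel$ is constant on each cluster and $\bs y^\perp$ has mean zero on each cluster. The matrix $H$ vanishes on the first subspace and preserves the second. By \eqref{eq:errors}, $\bs y^\parallel=\bs x^\infty+O(t^{-\beta})$ for some $\bs x^\infty$.

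If $y_1+\dots+y_n=0$, then the Cauchy-Schwarz inequality gives
\[
n\sum_{j=1}^ny_j^2=\sum_{i<l}(y_l-y_i)^2\leq\sum_{j=1}^{n-1}(y_{j+1}-y_j)^2\sum_{i\leq j<l}(l-i)=\frac n2\sum_{j=1}^{n-1}j(n-j)(y_{j+1}-y_j)^2 .
\]
By \eqref{eq:xstar} and \eqref{eq:hessian}, this means that $\mathrm D\cF(\bs x^*)\geq2t^{-2}$ on the second subspace. Since $\bs y$ is bounded, $H\gtrsim t^{-2}$ there, and Lemma~\ref{lem:convex}(ii) shows that $\bs y^\perp\to0$. Consequently $H\geq(2-o(1))t^{-2}$ on this subspace. As $\beta(\beta+1)<2$, a second application of the lemma gives $\bs y^\perp=O(t^{-\beta})$. Finally, $|\bs\mu|+\|\eps\|_{H^1}\lesssim t^{-\theta}\leq t^{-\beta}$ by \eqref{eq:apriori}.
\end{proof}

\section{The manifold of pure multi-solitons}
\label{sec:unique}
In this section $\theta=\frac9{10}$, so $\beta=\frac45$.

\subsection{Uniqueness}
\begin{proposition}
\label{prop:lip}
Let $\delta$ be small enough. Let $u$ and $u^\sharp$ satisfy the hypotheses of Proposition~\ref{prop:apriori}, case \textup{(A)}, with the same $t_0$. If
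\[
D:=|\bs x(t_0)-\bs x^\sharp(t_0)|+|\bs a(t_0)-\bs a^\sharp(t_0)|\leq\tfrac12,
\]
then $\|u(t)-u^\sharp(t)\|\lesssim t_0^{3/2}D$ for all $t\geq t_0$.
\end{proposition}
\begin{proof}
Let $\bs y:=\bs x-\bs x^\sharp$, $\bs q:=\bs v-\bs v^\sharp$ and $w:=\eps-\eps^\sharp$. By \eqref{eq:mod} and \eqref{eq:H},
\begin{equation}
\label{eq:diff}
\bs y'=\bs q+(\bs\lambda-\bs\lambda^\sharp),\qquad\bs q'=H\bs y+(\cR-\cR^\sharp).
\end{equation}
We first apply Lemma~\ref{lem:convex}(i), using \eqref{eq:errors} for each solution separately. Since $t_0$ is large, we get $|\bs y|\leq1$ and
\[
\Xi:=\sup_{t\geq t_0}\big(|\bs y(t)|+t|\bs q(t)|\big)<\infty .
\]
In particular, $\omega$, $\rho$ and $\rho_*$ vary by bounded factors on the segment of $\cP_\delta$ joining $(\Gamma,\eps)$ to $(\Gamma^\sharp,\eps^\sharp)$. We integrate the derivative bounds of Lemma~\ref{lem:mod} along this segment and use \eqref{eq:apriori}. With $\bar r:=r+r^\sharp$, we obtain
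\begin{equation}
\label{eq:diff-bounds}
\begin{gathered}
|\bs\lambda-\bs\lambda^\sharp|\lesssim\|w\|_\loc+\Xi\bar r,\qquad\|h_i-h_i^\sharp\|_*\lesssim\delta\|w\|_\loc+\Xi\bar r,\\
|\cR-\cR^\sharp|\lesssim\bar r\|w\|_\loc+\Xi\big(\bar r^2+t^{-1-2\theta}\big).
\end{gathered}
\end{equation}

Subtracting the two equations \eqref{eq:eps}, we see that $w$ solves \eqref{eq:w} with $\zeta=\eps^\sharp$, and with $\lambda_k$, $h_0$, $h_1$ replaced by
\[
\lambda_k-\lambda_k^\sharp,\qquad h_0-h_0^\sharp+\sum_k\lambda_k^\sharp\px(S_k-S_k^\sharp),\qquad h_1-h_1^\sharp-(V-V^\sharp)\eps^\sharp .
\]
The orthogonality conditions give $\la w,R_k\ra=\la\eps^\sharp,R_k^\sharp-R_k\ra=O(\Xi\bar r)$, and the same bound holds for $\la w,\px R_k\ra$. Hence \eqref{eq:H2} holds with $s:=\Xi\bar r$.

To check \eqref{eq:H1}, note that \eqref{eq:apriori} implies
\[
\|\eps\|_{L^\infty}\leq\|\eps\|^{\frac12}\|\px\eps\|^{\frac12}\lesssim t^{\frac{1-6\theta}4}=t^{-\frac{11}{10}},
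\]
and likewise for $\eps^\sharp$. By \eqref{eq:strichartz}, $\int_t^{t+1}\|\px\eps^\sharp\|_{L^\infty}\lesssim1$. Summing over unit intervals, we obtain \eqref{eq:H1}.

We apply Proposition~\ref{prop:led} with $s_T=\|w(T)\|$ and let $T\to\infty$. We have $|\la w(t_0),\alpha_k\ra|\lesssim D$. We use \eqref{eq:exp-poly} for the first term of \eqref{eq:led}, and split the last integral at $\max(t_0,t/2)$. This gives
\begin{equation}
\label{eq:w-bound}
\|w(t)\|^2+\int_t^\infty\|w\|_\loc^2\lesssim N^2t^{1-4\theta},\qquad N:=t_0^{3/2}D+\Xi .
\end{equation}
From \eqref{eq:diff-bounds}, \eqref{eq:w-bound} and the Cauchy-Schwarz inequality on dyadic intervals,
\[
\int_t^\infty|\bs\lambda-\bs\lambda^\sharp|+t\int_t^\infty|\cR-\cR^\sharp|\lesssim Nt^{-\beta}.
\]
Applying Lemma~\ref{lem:convex}(i) to \eqref{eq:diff} once more, we find $\Xi\lesssim D+(t_0^{3/2}D+\Xi)t_0^{-\beta}$. Since $t_0\geq\delta^{-1/4}$ is large and $\Xi$ is finite, $\Xi\lesssim t_0^{3/2}D$. The conclusion follows from \eqref{eq:w-bound}.
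\end{proof}

\subsection{Existence}
Fix a small $\delta$. The constants in \eqref{eq:apriori} do not depend on $t_0$. We can thus fix $t_0\geq\delta^{-1/4}$ so large that \eqref{eq:apriori} implies $u(t)\in\cU_{\delta/2}$ for all $t\geq t_0$.

Let $\xi=(\bs x,\bs a)$ with all $\ell_k>1/\delta$. There is a unique linear combination $\eps^\xi$ of the functions $S_k,\px S_k,\alpha_k$ which is orthogonal to all $S_k$ and $\px S_k$, and satisfies $\la\eps^\xi,\alpha_k\ra=a_k$ whenever $d_k<0$. It depends continuously on $\xi$. Let $\cD'$ be the open set of such $\xi$ for which $\|\eps^\xi\|_{H^1}<\delta$. For $\xi\in\cD'$, the function $U(\bs x,\bs c)+\eps^\xi$ belongs to $\cU_\delta$ and has coordinates $\xi$. We choose $\eta$ so small that $\cD\subset\cD'$ and that \eqref{eq:init} holds for all coordinates in $\cD$.

\begin{proposition}
\label{prop:exist}
For each $\xi^0\in\cD$, there is a pure multi-soliton $u:[t_0,\infty)\to\cU_\delta$ such that $u(t_0)$ has coordinates $\xi^0$.
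\end{proposition}
\begin{proof}
Fix $T_1>t_0$. Let $\Omega$ be the set of $(T,\xi)\in[t_0,T_1]\times\cD'$ such that the solution with $u(T)=U(\bs x,\bs c)+\eps^\xi$ exists on $[t_0,T]$ and stays in $\cU_\delta$. Let $\Psi(T,\xi)$ be the coordinates of $u(t_0)$. By continuity of the flow, $\Omega$ is relatively open and $\Psi$ is continuous. Moreover, $\Psi(t_0,\cdot)$ is the identity of $\cD'$.

We claim that $\Psi^{-1}(\xi^0)$ is a compact subset of $\Omega$. It is bounded, because $|\bs x'|\lesssim1$ and $|\bs a|\lesssim\delta$. The corresponding solutions fall under case (B) of Proposition~\ref{prop:apriori}, so they stay in $\cU_{\delta/2}$. In particular, they are uniformly bounded in $H^1$. Let $(T,\xi)$ be a limit point. Then $\xi\in\cD'$. By the local theory, the associated solution exists on $[t_0,T]$ and takes values in the closure of $\cU_{\delta/2}$. Hence $(T,\xi)\in\Omega$, and the claim follows.

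The Brouwer degree of $\Psi(T,\cdot)$ at $\xi^0$ is therefore well defined. By homotopy invariance, it does not depend on $T\in[t_0,T_1]$, so it equals $1$. In particular, $\Psi(T_1,\xi)=\xi^0$ for some $\xi$.

Letting $T_1\to\infty$, we obtain solutions $u_n:[t_0,T_n]\to\cU_{\delta/2}$, with $T_n\to\infty$, which have coordinates $\xi^0$ at time $t_0$ and satisfy \eqref{eq:apriori} uniformly. Let $u$ be the limit given by Lemma~\ref{lem:weak}. For fixed $t$, a subsequence of $\Gamma_n(t)$ converges, and then $\eps_n(t)$ converges weakly in $H^1$. The orthogonality conditions and the bounds on $\bs\mu$, $\rho$, $\rho_*$ and $\|\eps\|_{H^1}$ pass to the limit. Thus $u(t)\in\cU_\delta$, and these limits form its decomposition. It follows that $u$ is a pure multi-soliton and that $u(t_0)$ has coordinates $\xi^0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classif}]
After a translation in time by $t_0$, assertion (i) and the Lipschitz bound in (ii) follow from Propositions~\ref{prop:exist} and~\ref{prop:lip}.

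If $\xi_n\to\xi$ in $\cD$, then $u_{\xi_n}(0)\to u_\xi(0)$ strongly in $L^2$ and weakly in $H^1$. All these functions have the same energy $\sum_kE(Q_{c_k})$. Hence $\|\px u_{\xi_n}(0)\|\to\|\px u_\xi(0)\|$, and the convergence is strong in $H^1$. The inverse map is given by the coordinates, so it is continuous. This proves (ii).

For large $t$, any pure multi-soliton stays in $\cU_\delta$ and has coordinates in $\cD$. By (i), it then belongs to $\cW_\loc$. Thus $\cW$ is covered by the images of the continuous injections $\xi\mapsto u_\xi(-m)$, $m=0,1,2,\dots$, each defined on the open set of $\xi\in\cD$ for which $u_\xi$ extends back to time $-m$. For $m\leq m'$, the transition map sends $\xi$ to the coordinates of $u_\xi(m'-m)$. It is defined exactly where these coordinates belong to $\cD$, which is an open condition. It is continuous and injective, hence a homeomorphism onto an open set, by invariance of domain. These maps form a countable atlas of dimension $K+K_u$, which proves (iii).
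\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
By Theorems~\ref{thm:asym} and~\ref{thm:classif}, only the uniqueness for $d(c)>0$ remains to be proved. In this case $K_u=0$. Let $u$ and $u^\sharp$ be two pure two-solitons. After replacing $u^\sharp$ by $-u^\sharp$ if necessary, they have the same signs. The distances $\ell_1$ and $\ell_1^\sharp$ are continuous and tend to infinity. So there are times $t_1,t_2$ such that $u(t_1),u^\sharp(t_2)\in\cW_\loc$ and $\ell_1(t_1)=\ell_1^\sharp(t_2)$. The set $\cW_\loc$ is invariant under translations in space, and a suitable translate of $u^\sharp(t_2)$ has the same coordinates as $u(t_1)$. By Theorem~\ref{thm:classif}(i), they are equal.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Combet} V.~Combet, \emph{Multi-soliton solutions for the supercritical gKdV equations}, Comm. Partial Differential Equations \textbf{36} (2011), 380--419.

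\bibitem{CMM} R.~C\^ote, Y.~Martel and F.~Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. \textbf{27} (2011), 273--302.

\bibitem{CM} S.~Cuccagna and M.~Maeda, \emph{On stabilization at a soliton for generalized Korteweg--De Vries pure power equation for any power $p\in(1,5)$}, arXiv:2502.05579.

\bibitem{EN} K.-J.~Engel and R.~Nagel, \emph{One-parameter semigroups for linear evolution equations}, Graduate Texts in Mathematics 194, Springer, 2000.

\bibitem{J} J.~Jendrej, \emph{Dynamics of strongly interacting unstable two-solitons for generalized Korteweg-de Vries equations}, Ann. Inst. Fourier \textbf{75} (2025), 1925--1985; arXiv:1802.06294.

\bibitem{JKL} J.~Jendrej, M.~Kowalczyk and A.~Lawrie, \emph{Dynamics of strongly interacting kink-antikink pairs for scalar fields on a line}, Duke Math. J. \textbf{171} (2022), 3643--3705.

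\bibitem{JL} J.~Jendrej and A.~Lawrie, \emph{Classification of kink clusters for scalar fields in dimension $1+1$}, arXiv:2412.16274.

\bibitem{Kato} T.~Kato, \emph{On the Cauchy problem for the (generalized) Korteweg-de Vries equation}, Studies in applied mathematics, Adv. Math. Suppl. Stud. 8, Academic Press, 1983, 93--128.

\bibitem{KPV} C.~E.~Kenig, G.~Ponce and L.~Vega, \emph{Well-posedness and scattering results for the generalized Korteweg-de Vries equation via the contraction principle}, Comm. Pure Appl. Math. \textbf{46} (1993), 527--620.

\bibitem{KM} H.~Koch and J.~L.~Marzuola, \emph{Small data scattering and soliton stability in $\dot H^{-1/6}$ for the quartic KdV equation}, Anal. PDE \textbf{5} (2012), 145--198.

\bibitem{LY} Y.~Lan and X.~Yuan, \emph{Construction of three-solitons with logarithmic distance for the mass-critical gKdV equations}, arXiv:2609.08085.

\bibitem{Martel05} Y.~Martel, \emph{Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg-de Vries equations}, Amer. J. Math. \textbf{127} (2005), 1103--1140.

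\bibitem{Martel06} Y.~Martel, \emph{Linear problems related to asymptotic stability of solitons of the generalized KdV equations}, SIAM J. Math. Anal. \textbf{38} (2006), 759--781.

\bibitem{MM08} Y.~Martel and F.~Merle, \emph{Asymptotic stability of solitons of the gKdV equations with general nonlinearity}, Math. Ann. \textbf{341} (2008), 391--427; arXiv:0706.1174.

\bibitem{MMT} Y.~Martel, F.~Merle and T.-P.~Tsai, \emph{Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations}, Comm. Math. Phys. \textbf{231} (2002), 347--373.

\bibitem{MT} T.~Mizumachi and N.~Tzvetkov, \emph{$L^2$-stability of solitary waves for the KdV equation via Pego and Weinstein's method}, arXiv:1403.5321.

\bibitem{Nguyen} T.~V.~Nguyen, \emph{Strongly interacting multi-solitons with logarithmic relative distance for the gKdV equation}, Nonlinearity \textbf{30} (2017), 4614--4648.

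\bibitem{PW92} R.~L.~Pego and M.~I.~Weinstein, \emph{Eigenvalues, and instabilities of solitary waves}, Philos. Trans. Roy. Soc. London Ser. A \textbf{340} (1992), 47--94.

\bibitem{PW94} R.~L.~Pego and M.~I.~Weinstein, \emph{Asymptotic stability of solitary waves}, Comm. Math. Phys. \textbf{164} (1994), 305--349.

\bibitem{WO} M.~Wadati and K.~Ohkuma, \emph{Multiple-pole solutions of the modified Korteweg-de Vries equation}, J. Phys. Soc. Japan \textbf{51} (1982), 2029--2035.

\end{thebibliography}
\end{document}
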